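\documentclass[a4paper,10pt]{article}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\hook}{\lrcorner\,}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Span}[1]{\operatorname{Span}\left\{#1\right\}}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Quaternionic contact structures as hyperk\"ahler reductions}
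\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We introduce a reduction for actions of $\Sp(1)$ that rotate the complex structures of a hyperk\"ahler manifold. The orbits that are isotropic for all three K\"ahler forms make up a quaternionic contact (qc) manifold, which is the conformal infinity of a quaternionic-K\"ahler metric given by a closed formula.

We prove that every real analytic integrable qc structure, and every quaternionic-K\"ahler metric of negative scalar curvature in dimension at least eight, arises locally in this way. It follows that analytic qc structures are locally pseudo-Einstein.

The reduction preserves completeness. We use it to deform every complete hyperk\"ahler manifold of dimension at least eight with such an action into a family of complete quaternionic-K\"ahler manifolds.
\end{abstract}

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
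\footnotetext{\emph{MSC class}: 53C26, 53C28, 53C17, 53D20}
\renewcommand{\thefootnote}{\arabic{footnote}}

Quaternionic contact structures are the boundary values of quaternionic-K\"ahler metrics of negative scalar curvature. Biquard \cite{Biquard} proved that a real analytic qc manifold of dimension at least eleven is the conformal infinity of a unique such metric, defined near the boundary; Duchemin \cite{Duchemin} did the same in dimension seven, under an integrability condition. LeBrun's deformations of quaternionic hyperbolic space \cite{LeBrun:complete} show that these structures depend on infinitely many parameters.

Analytic CR manifolds are hypersurfaces in complex manifolds, and one would like a similar extrinsic description of qc manifolds. They can be embedded in quaternionic manifolds \cite{Duchemin:hypersurfaces}, but the ambient space then has no preferred metric. If it is required to be hyperk\"ahler, very few survive: a qc hypersurface of a hyperk\"ahler manifold is conformal to a qc-Einstein one \cite{IMV:hypersurfaces}. Conti \cite{Conti} identified the qc Ricci tensor with a component $\chi_V$ of the intrinsic torsion, taking values in $S^2ES^2H+\Lambda^2_0E+\R$; in these terms, hypersurfaces only account for the case where $\chi_V$ can be made scalar.
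\smallskip

In this paper we show that hyperk\"ahler geometry contains all of analytic qc geometry, provided hypersurfaces are replaced by quotients.

Let $\Sp(1)$ act isometrically on a hyperk\"ahler manifold $B$, rotating the complex structures. Such an action is called permuting. It is not symplectic for any of the K\"ahler forms, but it determines an equivariant map $\mu$ from $B$ to the symmetric $3\times3$ matrices. We prove that, for a free action,
\[M=\mu^{-1}(0)/\Sp(1)\]
is an integrable qc manifold, and that the quotient of the set where $\mu$ is a negative multiple of the identity is a quaternionic-K\"ahler manifold with conformal infinity $M$ (Theorem~\ref{thm:reduction}). The metric is obtained from that of $B$ by linear algebra, and it is complete whenever $B$ is.

Our main result is the converse (Theorem~\ref{thm:realization}): a qc structure is locally of this form if and only if it is real analytic and integrable, and every quaternionic-K\"ahler metric of negative scalar curvature in dimension at least eight is locally a reduction. Even though the Swann bundle of such a metric is indefinite, $B$ can be taken to be positive definite. The reduction singles out a metric on the qc distribution, for which we show that $\chi_V$ has no component in $\Lambda^2_0E$. Thus, every analytic qc structure is locally pseudo-Einstein in the sense of \cite{IMV}; the CR counterpart of this statement is due to Lee \cite{Lee}.

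The last two sections are global. Reducing the product of a given manifold with Dancer's space of solutions to Nahm's equations \cite{Dancer}, we show that \emph{every} complete hyperk\"ahler manifold of dimension at least eight with a permuting action is a limit of complete quaternionic-K\"ahler manifolds of the same dimension, on which $\Sp(1)$ still acts (Theorem~\ref{thm:complete}). This applies for instance to the moduli spaces of monopoles of any charge $k\geq2$. A growth condition on $\mu$ ensures that the conformal infinity is compact.

The closest construction in the literature is the correspondence between hyperk\"ahler and quaternionic-K\"ahler manifolds with a circle symmetry \cite{Haydys,Hitchin,ACDM}. That correspondence only reaches metrics with a Killing field, whereas our reduction reaches all of them; Theorem~\ref{thm:complete} can be viewed as its non-abelian counterpart. The map $\mu$ goes back to the study of hyperk\"ahler potentials in \cite{Swann,BGM}. Its traceless part is an $\cO(4)$-valued moment map on the twistor space, and quotients by moment maps of this kind appear in LeBrun's construction of quaternionic-K\"ahler metrics from null geodesics \cite{LeBrun:conformal} and in Bielawski's twistor quotients \cite{Bielawski:quotients}.

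Theorem~\ref{thm:realization} is local. We do not determine which compact qc manifolds are reductions globally, nor which of them bound a complete quaternionic-K\"ahler metric.

\section{Permuting actions}
\label{sec:permuting}
Let $(B,g,I_1,I_2,I_3)$ be a hyperk\"ahler manifold, with $I_1I_2=I_3$ and $\omega_a=g(I_a\cdot,\cdot)$. The indices $a,b,c,d$ range over $\{1,2,3\}$, and all sums are written explicitly. An isometric action of $\Sp(1)$ is \emph{permuting} if it is generated by vector fields $K_a$ such that
\[[K_a,K_b]=\sum_c\epsilon_{abc}K_c,\qquad \mathcal{L}_{K_a}\omega_b=\sum_c\epsilon_{abc}\omega_c.\]
We set
\begin{equation}
\label{eqn:thetamu}
\theta_c=\frac12\sum_{a,b}\epsilon_{abc}K_a\hook\omega_b,\qquad \mu_{ab}=-\theta_b(K_a).
\end{equation}
The group acts on the indices through $\SO(3)$, and both $\theta$ and $\mu$ are equivariant. The following formulae are essentially those of \cite{Swann,BGM}; they hold in any signature.

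\begin{lemma}
\label{lemma:mu}
The matrix $\mu$ is symmetric, and
\begin{equation}
\label{eqn:moment}
d\theta_a=\omega_a,\qquad K_a\hook\omega_b=d\mu_{ab}+\sum_c\epsilon_{abc}\theta_c.
\end{equation}
At a point where $\mu=\rho\,\id$, we have $\omega_c(K_a,K_b)=\rho\,\epsilon_{abc}$.
\end{lemma}
\begin{proof}
Cartan's formula gives $d(K_a\hook\omega_b)=\sum_c\epsilon_{abc}\omega_c$, whence $d\theta_c=\omega_c$. Applied to $\mathcal{L}_{K_a}\theta_b=\sum_c\epsilon_{abc}\theta_c$, it gives the second equation. Skew-symmetrizing this equation, we see that the skew part of $\mu$ is locally constant; being equivariant, it is zero. If $\mu$ is scalar at a point, it is constant on its orbit, and the last claim follows by evaluating \eqref{eqn:moment} on $K_d$.
\end{proof}

In particular, $\mu^{-1}(0)$ is the union of the orbits that are isotropic for each $\omega_a$. The map $\mu$ is additive on products, and it scales like $g$.

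We decompose
\[\mu=\rho\,\id+P,\qquad \tr P=0,\]
and set $Y=P^{-1}(0)$. Let $G_{ab}=g(K_a,K_b)$ and $Z_a=I_aK_a$, so that $d\mu_{aa}=g(Z_a,\cdot)$. At each point of $Y$, denote by $W$ the orthogonal complement of the quaternionic span of $Z_1-Z_2$ and $Z_2-Z_3$. The three vectors $Z_a$ have the same orthogonal projection on $W$, which we call $Z$.

\begin{lemma}
\label{lemma:W}
Let $y$ be a point of $Y$ where $\rho\leq0$ and the $K_a$ are linearly independent. Then:
\begin{enumerate}
\item $P$ is a submersion at $y$, $W$ is the largest quaternionic subspace of $T_yY$, and
$T_yY=W\oplus\Span{K_1,K_2,K_3}$;
\item on $W$ we have $d\rho=g(Z,\cdot)$ and $\theta_a=g(I_aZ,\cdot)=-g(K_a,\cdot)$;
\item if $\rho(y)=0$, then $Z\neq0$, and the common kernel $\widetilde\cD$ of $d\rho,\theta_1,\theta_2,\theta_3$ in $W$ is the orthogonal complement of the quaternionic span of the $K_a$.
\end{enumerate}
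\end{lemma}
\begin{proof}
The projection of $K_a=-I_aZ_a$ on $W$ is $-I_aZ$. So, on $W$,
\[K_a\hook\omega_b=-g(I_bI_aZ,\cdot)=\delta_{ab}\,g(Z,\cdot)+\sum_c\epsilon_{abc}\,g(I_cZ,\cdot).\]
Comparing with \eqref{eqn:moment}, we obtain (2) and $W\subset\ker dP$. Conversely, a quaternionic subspace of $\ker dP$ is orthogonal to the differences $Z_a-Z_b$, and therefore contained in $W$.

The matrix $G-\rho\,\id$ is positive definite. By Lemma~\ref{lemma:mu},
\begin{equation}
\label{eqn:ZZ}
g(Z_2,Z_1)=-g(I_3K_2,K_1)=\omega_3(K_1,K_2)=\rho,
\end{equation}
and likewise for the other pairs. Suppose that $\sum S_{ab}\,d\mu_{ab}=0$ at $y$, with $S$ symmetric and traceless. Moving $y$ in its orbit, we can assume that $S$ is diagonal, so that $\sum_bS_{bb}Z_b=0$. The scalar product with $Z_a$ gives $S_{aa}(G_{aa}-\rho)=0$, i.e.\ $S=0$. Hence $dP$ is onto and $Y$ has codimension five.

If $\xi=\sum\xi_aK_a$ lies in $W$, then $g(K_a,\xi)=-\theta_a(\xi)=\rho\,\xi_a$ by (2); thus $(G-\rho\,\id)\xi=0$ and $\xi=0$. Since the $K_a$ are tangent to $Y$ and $W$ has codimension at most eight, (1) follows.

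If $\rho=0$, the span of the $K_a$ and its images under $I_1,I_2,I_3$ are pairwise orthogonal. The $Z_a$ are then independent over $\h$, which gives (3).
\end{proof}

\section{Qc reduction}
\label{sec:reduction}
Recall that a qc structure in dimension $4n+3$ is a distribution $\cD$ given locally as the common kernel of one-forms $\eta_1,\eta_2,\eta_3$, such that the $d\eta_a|_{\cD}$ are the K\"ahler forms of a quaternion Hermitian structure. It is \emph{integrable} if there are vector fields $R_a$ with
\begin{equation}
\label{eqn:reeb}
\eta_a(R_b)=\delta_{ab},\qquad (R_a\hook d\eta_b+R_b\hook d\eta_a)|_{\cD}=0;
\end{equation}
this is only a restriction for $n=1$. A metric has \emph{conformal infinity} $\cD$ if it is asymptotic to
$x^{-2}(dx^2+\sum\eta_a^2)+x^{-1}g_{\cD}$,
where $x$ is a defining function for the boundary and $g_{\cD}$ is the metric of the quaternion Hermitian structure \cite{Biquard,Duchemin}.

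\begin{theorem}
\label{thm:reduction}
Let $B$ be a hyperk\"ahler manifold of dimension $4n+12$, $n\geq1$, with a permuting action which is free on $Y\cap\{\rho\leq0\}$. Then
\[\overline X=(Y\cap\{\rho\leq0\})/\Sp(1)\]
is a manifold of dimension $4n+4$ with boundary $M=\mu^{-1}(0)/\Sp(1)$, and:
\begin{enumerate}
\item the forms $\theta_a$ induce an integrable qc structure on $M$;
\item the restriction to $W$ of
\begin{equation}
\label{eqn:metric}
-\frac1\rho\,g+\frac1{\rho^2}\bigl(d\rho^2+\theta_1^2+\theta_2^2+\theta_3^2\bigr)
\end{equation}
induces a quaternionic-K\"ahler metric $g_X$ on the interior $X$, with scalar curvature $-4(n+1)(n+3)$ and conformal infinity $M$;
\item if $B$ is complete or $\overline X$ is compact, then $g_X$ is complete.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lemma:W}, $Y$ is smooth near $\{\rho\leq 0\}$, zero is a regular value of $\rho|_Y$, and $W$ is an invariant distribution which projects isomorphically on $T\overline X$.

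Let $\psi$ be a local section of $\mu^{-1}(0)\to M$, and set $\eta_a=\psi^*\theta_a$. Since $\theta_a(K_b)=0$ on $\mu^{-1}(0)$, a change of section only rotates the $\eta_a$ by a function with values in $\SO(3)$. This affects neither the qc condition nor the existence of the $R_a$. We can therefore work at a point where $\psi_*$ takes values in $W$. There, $\psi_*$ identifies $\cD=\bigcap\ker\eta_a$ with the quaternionic space $\widetilde\cD$, and $d\eta_a$ with $\omega_a$. The projections $R_a$ of the vectors $I_aZ/|Z|^2$ satisfy $\eta_a(R_b)=\delta_{ab}$ and
\begin{equation}
\label{eqn:reebzero}
(R_a\hook d\eta_b)|_{\cD}=0.
\end{equation}
This proves (1).

On $Y\cap\{\rho<0\}$, the forms $A_a=-\theta_a/\rho$ are equivariant and satisfy $A_a(K_b)=\delta_{ab}$, so they define a principal connection over $X$. For $(a,b,c)$ a cyclic permutation, its curvature is
\[F_a=dA_a+A_b\wedge A_c=-\frac1\rho\,\omega_a+\frac1{\rho^2}\bigl(d\rho\wedge\theta_a+\theta_b\wedge\theta_c\bigr).\]
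The $F_a$ are horizontal, so they are determined by their restriction to $W$. There $d\rho,\theta_1,\theta_2,\theta_3$ are dual to $Z,I_1Z,I_2Z,I_3Z$, and it follows that
\[F_a=g_X(I_a\cdot,\cdot).\]
Thus the $F_a$ are the local K\"ahler forms of a quaternion Hermitian structure on $X$, whose metric is clearly positive definite. By the Bianchi identity,
\[dF_a=A_c\wedge F_b-A_b\wedge F_c.\]
In particular, $\sum F_a^2$ is closed and the $F_a$ generate a differential ideal. In dimension at least eight, this implies that $g_X$ is quaternionic-K\"ahler \cite[\S2]{Swann}. The $A_a$ are then the $\mathfrak{sp}(1)$-components of the Levi-Civita connection, and the equation $dA_a+A_b\wedge A_c=F_a$ says that the reduced scalar curvature is $-1$ (see \cite{AM}). Since $g$, $d\rho$ and $\theta_a$ are smooth on $W$ up to the boundary, \eqref{eqn:metric} has the required asymptotic form with $x=-\rho$.

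Consider now a curve of finite length in $X$. Since $|d\log(-\rho)|\leq1$, the function $\rho$ stays in a compact subset of $(-\infty,0)$ along the curve. If $\overline X$ is compact, the curve converges in $X$. In general, its lift tangent to $W$ has finite length for $g$; if $B$ is complete, the lift converges to a point of $Y\cap\{\rho<0\}$.
\end{proof}

\begin{remark}
Where $\rho<0$, the $K_a$ are automatically independent by Lemma~\ref{lemma:mu}. Without the assumption that the action be free, $X$ is therefore a quaternionic-K\"ahler orbifold.
\end{remark}

\section{Intrinsic torsion}
\label{sec:torsion}
The restriction of $g$ to $\widetilde\cD$ is a compatible metric on the qc distribution of a reduction, so it defines a qcm structure in the terminology of \cite{Conti}. We now show that its intrinsic torsion is constrained. As usual, $E$ and $H$ denote the standard representations of $\Sp(n)$ and $\Sp(1)$, so that
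\[\Lambda^2\cD^*=S^2E+S^2H+\Lambda^2_0ES^2H,\qquad S^2\cD^*=S^2ES^2H+\Lambda^2_0E+\R.\]

We need two facts on the Biquard connection, for which we refer to \cite{IMV} and \cite[\S2]{IvanovPetkov}. First, the forms $(R_a\hook d\eta_b)|_{\cD}$ are the restrictions to $\cD$ of its $\mathfrak{sp}(1)$ connection forms. Secondly, the $\Lambda^2_0E$ component of its Ricci tensor is a non-zero multiple of the $\Lambda^2_0ES^2H$ component of each $\mathfrak{sp}(1)$ curvature form, restricted to $\cD$. The metric is called \emph{pseudo-Einstein} if this component is zero. By \cite[\S10]{Conti}, this means that $\chi_V$ lies in $S^2ES^2H+\R$.

\begin{proposition}
\label{prop:pseudoEinstein}
The metric induced on the qc distribution of a reduction is pseudo-Einstein.
\end{proposition}
\begin{proof}
The distribution $W\cap\ker d\rho$ is a connection on $\mu^{-1}(0)\to M$. By \eqref{eqn:reebzero}, it agrees along $\cD$ with the $\mathfrak{sp}(1)$ part of the Biquard connection. So, on $\cD$, the two curvatures differ by combinations of the $\omega_a$.

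Given sections $w,w'$ of $\widetilde\cD$, we can write
\[[w,w']=w''-\sum_b\omega_b(w,w')\frac{I_bZ}{|Z|^2}+\sum_b\xi_b(w,w')K_b,\qquad w''\in\widetilde\cD,\]
where the $\xi_b$ are the curvature forms up to sign. Applying $\kappa_a=g(K_a,\cdot)$, which vanishes on $\widetilde\cD$, we find
\[\sum_bG_{ab}\,\xi_b=-d\kappa_a-\omega_a\quad\text{on }\widetilde\cD.\]
Since $K_a$ is a Killing field that preserves the span of the $I_b$, the skew endomorphism $\nabla K_a$ is the sum of a combination of the $I_b$ and a quaternionic-linear map. Hence $d\kappa_a$ restricts to an element of $S^2E+S^2H$, and so does each $\xi_b$.
\end{proof}

\section{Every analytic qc structure is a reduction}
\label{sec:realization}
We begin by recalling the twistor description of the structures that we wish to realize. Let $x$ be a point of a real analytic integrable qc manifold of dimension $4n+3$, or of a quaternionic-K\"ahler manifold of dimension $4n+4\geq8$ and negative scalar curvature. In both cases there is a twistor space, namely a complex contact manifold of dimension $2n+3$ with a real structure. It contains a real rational curve $\ell_x$ with normal bundle $\cO(1)^{2n+2}$, on which the contact line bundle has degree two. In the qc case, the original manifold parametrizes the real curves tangent to the contact distribution, its forms $\eta_a$ are obtained by applying the contact form to normal vector fields, and the curves on one side make up the quaternionic-K\"ahler filling. See \cite{Salamon,LeBrun:conformal}, \cite[Ch.~III]{Biquard} and \cite[\S\S3.1,~5]{Duchemin}.

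Near $\ell_x$, the contact line bundle has a square root. The associated principal $\C^*$-bundle $\cU$ carries a holomorphic one-form $\lambda$ of weight two, with $d\lambda$ symplectic, and an antiholomorphic map $j$ such that
\[j(tz)=\bar t\,j(z),\qquad j^2=-1,\qquad j^*\lambda=\bar\lambda.\]
On $\C^2\setminus\{0\}$ we set $j(\zeta_0,\zeta_1)=(-\bar\zeta_1,\bar\zeta_0)$, and we view sections of $\cO(k)$ as functions of weight $k$. Let $U$ be the space of holomorphic maps
\[q\colon\C^2\setminus\{0\}\to\cU\]
that commute with $\C^*$ and $j$, and cover a curve near $\ell_x$. The group $\h^*$ acts freely on $U$ by reparametrization. The space $T_qU$ consists of the real sections of
\[N_U=q^*T\cU/\C^*\cong\cO(1)^{2n+4},\]
and $\lambda$ maps it to the real sections of $\cO(2)$, defining three one-forms $\lambda_a$. By \cite{HKLR}, the $d\lambda_a$ are the K\"ahler forms of a pseudo-hyperk\"ahler structure $(g_U,J_a)$.

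This is the Swann bundle \cite{Swann}, extended across the boundary in the qc case; it has signature $(4n+4,4)$. If $e$ is the generator of $\R_+\subset\h^*$ such that $\mathcal{L}_e\lambda_a=\lambda_a$, the action of $\Sp(1)$ is permuting with $K_a=-J_ae$, and \eqref{eqn:thetamu} gives
\begin{equation}
\label{eqn:swann}
\theta_a=\lambda_a,\qquad \mu=\chi\,\id,\qquad \chi=g_U(e,e).
\end{equation}
The qc manifold is $\{\chi=0\}/\h^*$, with the $\lambda_a$ as contact forms. The quaternionic-K\"ahler manifold is $\{\chi<0\}/\h^*$, and up to scale its K\"ahler forms are the curvature of the connection $-\lambda_a/\chi$.
\smallskip

Our plan is to thicken a hypersurface of $U$ to a positive definite hyperk\"ahler manifold. We do so by adding two dimensions to the fibres of the twistor space, with a gluing in the spirit of \cite{Bielawski:quotients,Bielawski:complexification}.

Fix $q_0\in U$ over $x$. Then $g_U(e,e)\leq0$ at $q_0$, so $e$ is not orthogonal to any negative definite quaternionic line. Consequently, there is a vector $T\in T_{q_0}U$ with
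\[g_U(T,T)<0,\qquad g_U(T,e)=-1,\qquad g_U(T,K_a)=0.\]
Cover $\C P^1$ by the discs $|\zeta_1|<2|\zeta_0|$ and $|\zeta_0|<2|\zeta_1|$, with $\ell_x$ parametrized by $q_0$. Shrinking $\cU$, we obtain a corresponding cover by invariant open sets $\cU_0$ and $\cU_\infty=j(\cU_0)$, whose intersection $\cU'$ has Stein quotient by $\C^*$.

Let $\Phi$, $\Psi$ be holomorphic functions on $\cU'$ of weights $-2$ and $-6$, satisfying the reality conditions
\begin{equation}
\label{eqn:reality}
\Phi\circ j=-\overline\Phi,\qquad \Psi\circ j=-\overline\Psi.
\end{equation}
Then $\Phi$ is a cocycle, and its pullback defines a real function $u$ on $U$ by
\[[\Phi\circ q]=u(q)\Bigl[\frac1{\zeta_0\zeta_1}\Bigr]\in H^1(\C P^1,\cO(-2)).\]
This function is $\Sp(1)$-invariant and satisfies $du(e)=-u$. Its differential at $q_0$ is the class of $d\Phi$ in $H^1(N_U^*(-2))=H^0(N_U)^*$. The values of $\Phi$ on the image of $q_0$ and its normal derivatives can be prescribed freely, by the Stein property. The former determine $u(q_0)$, and hence $du$ on $\Span{e,K_a}$; the latter determine the rest of $du$. After averaging to achieve \eqref{eqn:reality}, we can therefore assume that
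\begin{equation}
\label{eqn:du}
u(q_0)=1,\qquad du_{q_0}=g_U(T,\cdot).
\end{equation}
The function $\Psi$ will be chosen below.

Equip $\cU_0\times\C^2$ and $\cU_\infty\times\C^2$ with the symplectic form $d\lambda+df\wedge d\tau$, where the new coordinates $\tau$ and $f$ have weights $-2$ and $4$. We glue invariant neighbourhoods of $\{f=0\}$ in these two manifolds by the time-one flow of the Hamiltonian
\[f\Phi+\tfrac12f^2\Psi.\]
We choose the sign of the flow so that it restricts to $(z,\tau)\mapsto(z,\tau+\Phi(z))$ on $\{f=0\}$. The flow commutes with $\C^*$ and with translations in $\tau$. After shrinking, the result is a complex symplectic manifold $\cB$ with an action of $\C^*\ltimes\C$, which we identify with the upper triangular subgroup $L$ of $\SL(2,\C)$. By \eqref{eqn:reality}, the formula $j(z,\tau,f)=(jz,\bar\tau,\bar f)$ defines an antiholomorphic map of $\cB$ that swaps the two charts.

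The group $\SL(2,\C)$ has a similar description. Let $\zeta$ be the first column of a matrix, and write the second as $(0,1/\zeta_0)+\tau\zeta$ or $(-1/\zeta_1,0)+\tau'\zeta$. Then
\[\tau'=\tau+\frac1{\zeta_0\zeta_1}.\]
Right multiplication by $L$ acts by rescaling and translating $\tau$ as above, and applying $j$ to both columns gives $\tau'\circ j=\bar\tau$.

It follows that
\[\mathcal{Z}=\SL(2,\C)\times_L\cB\to\C P^1\]
has an $\cO(2)$-valued symplectic form along the fibres, a compatible real structure covering the antipodal map, and an action of $\Sp(1)$ preserving both. Its sections are the $L$-equivariant maps $\SL(2,\C)\to\cB$. Comparing the two gluings, we see that each $q\in U$ with $u(q)=1$ lifts to a section $\sigma_q$ contained in $\{f=0\}$. The lift is unique, because $H^0(\cO(-2))=0$, and therefore real.

Let $N$ be the normal bundle of $\sigma_{q_0}$. It is a bundle with a real structure and an $\cO(2)$-valued symplectic form; if it is a sum of copies of $\cO(1)$, these define a quaternion Hermitian metric on its real sections \cite{HKLR}.

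\begin{lemma}
\label{lemma:positive}
For a suitable choice of $\Psi$, $N$ is isomorphic to $\cO(1)^{2n+6}$ and this metric is positive definite.
\end{lemma}
\begin{proof}
The vector $\partial_\tau$ and the kernel of $df$ define a filtration
\[N_1\subset N_2=N_1^\perp\subset N,\qquad N_1=\cO(-2),\quad N_2/N_1=N_U,\quad N/N_2=\cO(4).\]
Linearizing the gluing map shows that the extension $N_2$ has class $du$. It also shows that $\Psi$ only affects the class of $N$ in $H^1(N_2(-4))$, to which it adds the image of $[\Psi\circ q_0]\in H^1(\cO(-6))$.

Split $N_U=N_+\oplus N_-$, where $N_-\cong\cO(1)^2$ corresponds to the quaternionic line $\h T$ and $N_+$ to its orthogonal complement, which is positive definite. By \eqref{eqn:du}, the extension $N_2$ splits over $N_+$. It does so uniquely, since there is no non-zero map $\cO(1)\to\cO(-2)$. Thus $N_+$ is a real symplectic subbundle of $N$, and it suffices to study its symplectic complement $N'$. This has a filtration $N_1\subset N_2'\subset N'$ with quotients
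\begin{equation}
\label{eqn:graded}
\cO(-2),\qquad N_-,\qquad \cO(4).
\end{equation}

Let $\Sp(1)$ act on $\h T$ by conjugation, fixing $T$. This makes $N_-$ a homogeneous bundle on $\C P^1$. The degrees in \eqref{eqn:graded} increase, so there are no non-zero maps from one quotient to an earlier one. Hence an extension of these bundles is homogeneous, in a unique way, as soon as its class is invariant. This is the case for $N_2'$, by \eqref{eqn:du}, and therefore also for $N'/N_1\cong(N_2')^*(2)$; neither extension splits. Consider the exact sequence
\[0\to H^1(\cO(-6))\to H^1(N_2'(-4))\to H^1(N_-(-4))\to0.\]
The class of $N'$ projects to the invariant, non-zero class of $N'/N_1$. Since the first term is the irreducible representation $S^4H$, that class has a unique invariant lift, which is real by uniqueness. We can therefore choose $\Psi$, subject to \eqref{eqn:reality}, so that the class of $N'$ is this lift. Then $N'$ is homogeneous. For the same reason of degrees, its symplectic form and real structure are determined by the data they induce on \eqref{eqn:graded}, so they are invariant too.

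The connecting map $H^0(N_-(-1))\to H^1(\cO(-3))$ is a non-zero equivariant map between irreducible representations, hence an isomorphism. So $N_2'(-1)$ has no cohomology, i.e.\ $N_2'\cong\cO^3$. By Serre duality, the class of $N'$ can now be identified with the connecting map $H^0(\cO(2))\to H^1(N_2'(-2))$. This map is non-zero and equivariant, hence injective. Thus $H^0(N'(-2))=0$; since $N'$ has rank four and degree four, it is isomorphic to $\cO(1)^4$.

Moreover,
\[H^0(N'(-1))\cong H^0(\cO(3))=S^3H\]
is irreducible, so the invariant metric $g'$ on the space $V'$ of real sections of $N'$ is definite. It remains to find its sign. The real sections of $N_2'$ project isomorphically onto the kernel of $du$ in $\h T$; let $k_a\in V'$ be the lift of $J_aT$. The vector $\sum I_ak_a$ is invariant, and $V'\otimes\C=S^3H\otimes H$ contains no trivial submodule, so $\sum I_ak_a=0$. The three summands have the same square norm $\gamma$. Computing as in \eqref{eqn:ZZ}, and using that the symplectic form on $N_2$ is pulled back from $N_U$, we obtain
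\[-\frac\gamma2=g'(I_2k_2,I_1k_1)=g'(I_3k_1,k_2)=g_U(J_3J_1T,J_2T)=g_U(T,T)<0.\]
Thus $\gamma>0$.
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{thm:realization}
A qc structure of dimension $4n+3\geq7$ is locally the reduction of a hyperk\"ahler manifold of dimension $4n+12$ if and only if it is real analytic and integrable.

Every quaternionic-K\"ahler metric of negative scalar curvature in dimension $4n+4\geq8$ is locally homothetic to a metric of the form \eqref{eqn:metric}.
\end{theorem}
\begin{proof}
Hyperk\"ahler metrics and their Killing fields are real analytic. Together with Theorem~\ref{thm:reduction}, this shows that the conditions in the first statement are necessary.

For the converse and for the second statement, choose $\Psi$ as in Lemma~\ref{lemma:positive}. By \cite[Theorem 3.3]{HKLR}, the real sections of $\mathcal{Z}$ near the $\Sp(1)$-orbit of $\sigma_{q_0}$ form a hyperk\"ahler manifold $B$ of dimension $4n+12$. It is positive definite, and the action of $\Sp(1)$ on $\mathcal{Z}$ induces a permuting action on $B$. This action is free at $\sigma_{q_0}$, and we can shrink $B$ so that it is free everywhere.

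Let $Y'$ be a small invariant neighbourhood of $q_0$ in the hypersurface $\{u=1\}$ of $U$. Since $du(e)\neq0$, we can identify $Y'$ with an open subset of $U/\R_+$. The map $q\mapsto\sigma_q$ is an equivariant embedding $Y'\to B$. It pulls back $\omega_a$ to $d\lambda_a$, because the symplectic form of $\cB$ restricts to $d\lambda$ on $\{f=0\}$. The definitions \eqref{eqn:thetamu} only involve the forms $\omega_a$ and the action, so \eqref{eqn:swann} shows that it pulls back $\theta_a$ to $\lambda_a$ and $\mu$ to $\chi\,\id$.

In particular, $Y'$ is mapped into $Y$, and $\rho=\chi\leq0$ at $q_0$. By Lemma~\ref{lemma:W}, $Y$ is a manifold of dimension $4n+7$ near $\sigma_{q_0}$; this is the dimension of $Y'$, so the two coincide locally. Under this identification, the contact forms $\theta_a$ and the connection $-\theta_a/\rho$ of Theorem~\ref{thm:reduction} become $\lambda_a$ and $-\lambda_a/\chi$, which define the given structure.
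\end{proof}

Combining with Proposition~\ref{prop:pseudoEinstein}, we obtain:

\begin{corollary}
\label{cor:pseudoEinstein}
Each point of a real analytic qc manifold of dimension at least eleven has a neighbourhood with a pseudo-Einstein compatible metric.
\end{corollary}

\section{Nahm's equations}
\label{sec:nahm}
In order to apply Theorem~\ref{thm:reduction} globally, we need a hyperk\"ahler manifold on which the action is free and $\rho$ takes negative values. In this section we compute $\mu$ for an eight-dimensional example.

Fix an orthonormal basis of $\mathfrak{sp}(1)$ with $[e_a,e_b]=\sum_c\epsilon_{abc}e_c$. Consider the maps $T_0,\dots,T_3\colon(0,1]\to\mathfrak{sp}(1)$ such that $T_0$ and $T_a-e_a/s$ extend smoothly to $s=0$, and Nahm's equations
\[\dot T_a+[T_0,T_a]+[T_b,T_c]=0\]
hold for $(a,b,c)$ cyclic. Let $D$ be their quotient by the gauge transformations that are trivial at both endpoints. Dancer \cite{Dancer} proved that $D$ is a hyperk\"ahler manifold of dimension eight, with K\"ahler forms
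\[\omega_a=\int_0^1\bigl(\langle dT_0\wedge dT_a\rangle+\langle dT_b\wedge dT_c\rangle\bigr)\,ds.\]
There are two commuting actions of $\Sp(1)$. The first is triholomorphic, and is given by gauge transformations that are trivial at $s=0$. The second is permuting: it rotates $T_1,T_2,T_3$, and restores the residue by a gauge transformation that is trivial at $s=1$. Explicitly,
\begin{equation}
\label{eqn:K1}
K_1=\bigl(-\dot\xi+[\xi,T_0],\ [\xi,T_1],\ T_3+[\xi,T_2],\ -T_2+[\xi,T_3]\bigr),
\end{equation}
where $\xi(0)=-e_1$ and $\xi(1)=0$; the other generators are obtained by cyclic permutation.

For a traceless symmetric $3\times3$ matrix $S$, let $\wp_S$ be the (possibly degenerate) Weierstrass function defined by
\[\dot\wp_S^2=4\det(\wp_S\id+S),\qquad \wp_S=s^{-2}+O(s^2).\]
It satisfies $\wp_{r^2S}(s)=r^2\wp_S(rs)$. For real $s$, the matrix $\wp_S\id+S$ is positive semidefinite, so $\wp_S\geq0$. Denote by $\cA$ the set of those $S$ for which $\wp_S$ has no pole in $(0,1]$; it is open and star-shaped. We define
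\[\varphi\colon\cA\to\R,\qquad \varphi(S)=1-\int_0^1\bigl(\wp_S(s)-s^{-2}\bigr)\,ds.\]

\begin{lemma}
\label{lemma:dancer}
There is a diffeomorphism $D\cong\Sp(1)\times\cA$ under which the triholomorphic and the permuting action are respectively
\[v\cdot(\gamma,S)=(v\gamma,S),\qquad v\cdot(\gamma,S)=(\gamma v^{-1},vSv^{-1}),\]
and
\[\mu=-\varphi(S)\,\id-\tfrac12S.\]
\end{lemma}
\begin{proof}
The parametrization is that of \cite{Dancer}; we recall it for the sake of the formulae. By Nahm's equations, the traceless part $S$ of the matrix $\langle T_a,T_b\rangle$ does not depend on $s$. Each solution is obtained from one with $T_0=0$ by a unique gauge transformation trivial at $s=0$; let $\gamma$ be its value at $s=1$.

Suppose that $T_0=0$ and, after a rotation, that $S$ is diagonal. Then the $T_a$ are orthogonal, so $\dot T_a$ is parallel to $T_a$ and $T_a=f_ae_a$. The equations $\dot f_a=-f_bf_c$ give $f_a^2=\wp_S+S_{aa}$. In general, therefore,
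\begin{equation}
\label{eqn:solution}
T_a=\sum_b\bigl((\wp_S\id+S)^{1/2}\bigr)_{ab}\,e_b=\frac{e_a}s+O(s)
\end{equation}
near $s=0$. This solution depends analytically on $S$, and extends to $(0,1]$ precisely when $S\in\cA$. The form of the two actions follows.

Let $(\tau_0,\dots,\tau_3)$ be a solution of the linearized equations. Inserting \eqref{eqn:K1} in $\omega_1$ and integrating by parts, the terms in $\xi$ combine into the linearized Nahm equation and a boundary term:
\[\omega_1(K_1,\tau)=\int_0^1\bigl(\langle T_2,\tau_2\rangle+\langle T_3,\tau_3\rangle\bigr)\,ds-\langle e_1,\tau_1(0)\rangle.\]
Every solution is obtained from \eqref{eqn:solution} by a gauge transformation trivial at $s=0$, so the constant term of $T_a$ at $s=0$ is orthogonal to $e_a$. Hence the boundary term vanishes and the integral converges. By \eqref{eqn:moment},
\[d\mu_{11}=\frac12\,d\int_0^1\bigl(|T_2|^2+|T_3|^2-2s^{-2}\bigr)\,ds=d\bigl(-\varphi(S)-\tfrac12S_{11}\bigr).\]
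By equivariance, the formula for $\mu$ holds up to a constant multiple of the identity.

To find the constant, consider the solution $T_0=0$, $T_a=e_a/s$, for which $S=0$ and $\varphi=1$. Taking $\xi=(s-1)e_a$, we get
\[K_1=(-e_1,0,e_3,-e_2),\qquad K_2=(-e_2,-e_3,0,e_1).\]
By Lemma~\ref{lemma:mu}, $\rho=\omega_3(K_1,K_2)=-1$ at this point, as required.
\end{proof}

\begin{lemma}
\label{lemma:phi}
The function $\varphi$ tends to $-\infty$ at each boundary point of $\cA$, and $\varphi(S)\leq C(1+|S|)^{1/2}$ for some constant $C$.
\end{lemma}
\begin{proof}
By homogeneity, there are positive constants $c_1$, $c_2$ such that
\[|\wp_S(s)-s^{-2}|\leq c_1|S|\quad\text{whenever } s^2|S|\leq c_2.\]
If $S_0$ is a boundary point of $\cA$, then $\wp_{S_0}$ has a double pole in $(0,1]$. Since $\wp_S\geq0$, the first claim follows from Fatou's lemma. For the second, split the integral at $\delta=\min\{1,(c_2/|S|)^{1/2}\}$; this gives $\varphi(S)\leq c_1|S|\delta+1/\delta$.
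\end{proof}

\section{Complete metrics}
\label{sec:complete}
Let $(B_0,g_0)$ be a hyperk\"ahler manifold with a permuting action, and write $\mu_0=\rho_0\id+P_0$. For $t>0$, set
\[X_t=\bigl\{b\in B_0\mid 2tP_0(b)\in\cA,\ \ t\rho_0(b)<\varphi(2tP_0(b))\bigr\}.\]

\begin{theorem}
\label{thm:complete}
Suppose that $B_0$ is complete and has dimension at least eight. Then:
\begin{enumerate}
\item $X_t$ carries a complete, $\Sp(1)$-invariant quaternionic-K\"ahler metric $g_t$ of negative scalar curvature; its boundary in $B_0$ is a smooth hypersurface with an integrable qc structure, which is the conformal infinity of $g_t$;
\item each compact subset of $B_0$ is contained in $X_t$ for small $t$, and $t^{-1}g_t$ converges to $g_0$ smoothly on compact sets as $t\to0$;
\item if the sets $\{\rho_0\leq c\}$ are compact and $|P_0|\leq C(1+|\rho_0|)$, then the closure of $X_t$ is compact.
\end{enumerate}
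\end{theorem}
\begin{proof}
Let $B$ be the product of $D$ and $(B_0,tg_0)$, with the diagonal permuting action. By Lemma~\ref{lemma:dancer}, the action is free, $\{\gamma=1\}$ is a global slice, and
\[P=tP_0-\tfrac12S,\qquad \rho=t\rho_0-\varphi(S).\]
So $Y$ is given by $S=2tP_0$, and the slice identifies $X$ with $X_t$. By Lemma~\ref{lemma:phi}, it identifies $\overline X$ with a closed subset of $B_0$. The triholomorphic action on $D$ preserves all the data, so it descends to an isometric action on $X_t$. Since $(v,S,b)$ is in the orbit of $(1,vSv^{-1},vb)$, this is the original action on $B_0$.

Except for completeness, (1) now follows from Theorem~\ref{thm:reduction}. As in its proof, along a curve of finite length in $X_t$ the function $\rho$ stays in a compact subset of $(-\infty,0)$, and the lift tangent to $W$ has finite length in $B$. The component of the lift in $B_0$ converges, hence so does $S=2tP_0$. Since $\varphi(S)=t\rho_0-\rho$ is bounded, the limit of $S$ lies in $\cA$ by Lemma~\ref{lemma:phi}. The lift therefore converges in $Y\cap\{\rho<0\}$.

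Since $\varphi(0)=1$, a compact subset of $B_0$ is contained in $X_t$ for small $t$, and $\rho=-1+O(t)$ on it. A vector $v\in T_bB_0$ corresponds to a vector $\tilde v$ tangent to the slice, whose component in $TD$ is $O(t)$. Its projection on $W$ is $w=\tilde v-\sum\xi_aK_a$, and Lemma~\ref{lemma:W}(2) gives
\[\sum_b(G_{ab}-\rho\,\delta_{ab})\,\xi_b=g(K_a,\tilde v)+\theta_a(\tilde v).\]
The right hand side is $O(t)$, and the matrix on the left has a positive definite limit, so $\xi=O(t)$. Hence $g(w,w)=tg_0(v,v)+O(t^2)$, while $d\rho(w)$ and $\theta_a(w)$ are $O(t)$. All these quantities are smooth in $(t,b)$ up to $t=0$, so \eqref{eqn:metric} yields (2).

Finally, under the hypotheses of (3), Lemma~\ref{lemma:phi} shows that
\[t\rho_0\leq C'(1+|\rho_0|)^{1/2}\]
on $X_t$. Thus $\rho_0$ is bounded above there.
\end{proof}

\begin{example}
Let $B_0=\h^{n+1}$, with $\Sp(1)$ acting by scalars. Then $P_0=0$ and $\rho_0=|v|^2/4$, so $X_1$ is the ball of radius two. The distribution $W$ is the tangent bundle of $B_0$, and \eqref{eqn:metric} is the usual expression for the quaternionic hyperbolic metric.
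\end{example}

\begin{example}
The moduli space of $\mathrm{SU}(2)$ monopoles of charge $k$ is a complete hyperk\"ahler manifold of dimension $4k$, on which the rotations of $\R^3$ induce a permuting action \cite{AtiyahHitchin}. By Theorem~\ref{thm:complete}, for $k\geq2$ its metric is a limit of complete, rotationally symmetric quaternionic-K\"ahler metrics. The same holds for any product of such spaces.
\end{example}

\begin{example}
Let $G$ be a compact connected Lie group of dimension $d\geq2$ with a bi-invariant metric. The smooth $\mathfrak{g}$-valued solutions of Nahm's equations on $[0,1]$ give a complete hyperk\"ahler metric on $B_0=T^*G^{\C}$, with a permuting action \cite{Kronheimer,DancerSwann}. As a manifold, $B_0$ is the product of $G$ and the star-shaped set of initial values $(T_1,T_2,T_3)(0)$ of solutions with $T_0=0$. Computing as in Lemma~\ref{lemma:dancer}, we find
\[(\mu_0)_{ab}=\frac12\int_0^1\Bigl(\delta_{ab}\sum_c|T_c|^2-\langle T_a,T_b\rangle\Bigr)\,ds.\]
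This matrix is positive semidefinite, so $|P_0|\leq C\rho_0$. By Gronwall's inequality, a bound on $\rho_0$ gives a uniform bound on the solution. Hence Theorem~\ref{thm:complete}(3) applies for every $t$.

Along the ray $rT(rs)$ through a non-zero solution $T$ with $S=2tP_0(T)$,
\[\frac\rho r=-\frac1r+\int_0^r\Bigl(\frac t3\sum_a|T_a|^2+\wp_S-s^{-2}\Bigr)\,ds.\]
The right hand side has positive derivative in $r$, so each ray meets the boundary once, transversally. We obtain a one-parameter family of complete quaternionic-K\"ahler metrics on $G\times\R^{3d}$, whose conformal infinities are integrable qc structures on $G\times S^{3d-1}$.
\end{example}

\end{document}
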